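\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\vol}{\mathsf{vol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\title{A Simple Cutting Plane Method via Barycentric Coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the convex feasibility problem, a convex set $K\subseteq[-R,R]^n$ is accessed through a separation oracle, and one must find a point of $K$ or conclude that no ball of radius $\epsilon$ fits inside it. Jiang, Lee, Song and Wong showed that $O(n\log\kappa)$ oracle calls and $O(n^3\log\kappa)$ further operations suffice, where $\kappa=nR/\epsilon$. We give a short proof of their theorem by means of a new deterministic algorithm.
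\begin{itemize}
\item Unlike the original proof [Jiang, Lee, Song and Wong, STOC 2020], ours uses neither Vaidya's analysis nor a data structure for approximate leverage scores.
\item Unlike the recent deterministic proof [Obozov and Gasnikov, 2026], ours has no barrier function, no recentering and no fast matrix multiplication.
\end{itemize}
The algorithm encloses an affine image of $K$ in the convex hull of $O(n)$ points and obtains each query from an explicit weighted sum of these points. Its matrix changes only by scalings and rank-one updates. The analysis needs the Sherman-Morrison formula and Bernoulli's inequality.
\end{abstract}

\section{Introduction}

A cutting plane method searches for a point in a convex set $K$ by querying a \emph{separation oracle}, which answers each unsuccessful guess with a half-space containing $K$. Such a method is judged by the number of queries it makes and by the time it spends choosing them. The ellipsoid method \cite{yn76,s77,k80} needs only a rank-one update per query, but it makes $O(n^2\log\kappa)$ queries. Vaidya \cite{v89} brought this number down to $O(n\log\kappa)$, with a matrix inversion in every iteration.

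Jiang, Lee, Song and Wong \cite{jlsw20}, improving on \cite{lsw15}, proved that Vaidya's query bound is compatible with $O(n^2)$ amortized time per query. Obozov and Gasnikov \cite{og26} recently gave a deterministic algorithm with this guarantee (see Table~\ref{tab:methods}). Both proofs track the minimizer of a barrier function, and both do so with a multi-level data structure built on fast matrix multiplication. One may therefore ask: \emph{can the same bound be reached by explicit rank-one updates, with an analysis about as short as that of the ellipsoid method?} We show that it can.

\begin{theorem}[Main result, informal version of Theorem~\ref{thm:main}]\label{thm:intro}
The feasibility problem is solved by a deterministic cutting plane method in time $O(n\cdot\SO\log\kappa+n^3\log\kappa)$, where $\SO$ is the cost of one oracle call. The method does not use fast matrix multiplication.
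\end{theorem}

This is the main theorem of \cite{jlsw20} (Theorems 1.1 and 4.1 there) at full strength. The running time is due to \cite{jlsw20} and determinism is due to \cite{og26}. Our contribution is the algorithm and its proof. To our knowledge, the bound was not previously known without fast matrix multiplication.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|l|l|l|}
\hline
{\bf Reference} & {\bf Year} & {\bf Oracle Calls} & {\bf Additional Time} & {\bf Deterministic} & {\bf FMM}\\ \hline\hline
\cite{yn76,s77,k80} & 1976--80 & $n^2\log\kappa$ & $n^4\log\kappa$ & Yes & No\\ \hline
\cite{v89} & 1989 & $n\log\kappa$ & $n^{\omega+1}\log\kappa$ & Yes & Yes\\ \hline
\cite{lsw15} & 2015 & $n\log\kappa$ & $n^3\log^{O(1)}\kappa$ & No & Yes\\ \hline
\cite{jlsw20} & 2020 & $n\log\kappa$ & $n^3\log\kappa$ & No & Yes\\ \hline
\cite{og26} & 2026 & $n\log\kappa$ & $n^3\log\kappa$ & Yes & Yes\\ \hline
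Theorem~\ref{thm:intro} & 2026 & $n\log\kappa$ & $n^3\log\kappa$ & Yes & No\\ \hline
\end{tabular}
\caption{Upper bounds for the feasibility problem, up to constant factors. FMM indicates the use of fast matrix multiplication, whose exponent is $\omega$.}\label{tab:methods}
\end{table}

\subsection{Previous works}

All the methods in Table~\ref{tab:methods} address the following task.
\begin{itemize}
\item[] \textbf{Feasibility Problem}: The input is a number $\epsilon>0$ and a separation oracle for a convex set $K\subseteq[-R,R]^n$. Output a point of $K$, or correctly report that $K$ contains no ball of radius $\epsilon$. We write $\kappa=nR/\epsilon$.
\end{itemize}

\paragraph{Vaidya's method.}
Vaidya keeps a polytope $\{x:Ax\ge b\}$ with $O(n)$ constraints and queries an approximate minimizer of $\log\det(A^\top S_x^{-2}A)$, where $S_x$ is the diagonal matrix of slacks. Constraints with small leverage score are discarded, and Newton-type steps restore the minimizer after each change. Moving $x$ changes every slack, so the matrix $A^\top S_x^{-2}A$ undergoes a full-rank update. This is the expensive step.

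\paragraph{Jiang-Lee-Song-Wong method.}
The algorithm of \cite{jlsw20} runs Vaidya's method on estimated leverage scores. The estimates come from a three-layer randomized data structure, which combines batched low-rank updates, inverse maintenance, numerical integration, sketching and several rectangular matrix multiplication algorithms.

\paragraph{Obozov-Gasnikov method.}
The simplest earlier proof we know is in \cite[Section 4 and Appendices B--D]{og26}. It keeps exact leverage scores for \emph{reference} slacks, which are corrected one at a time by rank-one updates. Its potential combines a linearized volumetric barrier, a logarithmic barrier, a penalty for outdated references, a regularizer and the tangents of deleted constraints. Each edit is followed by recentering. This requires a second matrix, built from the true slacks, whose inverse is approximated by a dyadic hierarchy of snapshots using matrix multiplication with exponent $2.4$. That paper also proves sharper bounds for small $R/\epsilon$, and lower bounds, which we do not address.

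\subsection{Overview of our approach}

We attach a point $z_i\in\R^n$ to each constraint normal $a_i$, and work with the nonsymmetric matrix $J=\sum_i z_ia_i^\top$ in place of a Hessian. A new cut still rescales every $a_i$. However, we rescale $z_i$ by the reciprocal factor, so this causes no change in $J$. As long as the points $z_i$ are bounded, a large value of $|\det J|$ certifies that $K$ has small volume. The certificate does not depend on any point being close to a center, and so there is no need to recenter.

\subsection{Related works}

Several of our ingredients have earlier sources. Enclosing $K$ in a simplex, and responding to a cut by sliding vertices along rays from a fixed vertex, is the method of Yamnitsky and Levin \cite{yl82}. Our enclosure is a version of theirs with $O(n)$ points in place of $n+1$. The resulting update of $J$ is Shor's space dilation \cite{s77}. Measuring progress by a determinant and discarding a constraint of small score are due to Vaidya \cite{v89}. Repairing a single constraint once it has drifted, and charging the repair to a potential, appears in \cite{av95} and \cite{og26}. The latter also maintains exact scores under rank-one updates, as we do. Finally, our potential was suggested by the dual of the maximum inscribed ellipsoid problem, the problem on which \cite{tke88} is based. We replace its norm constraints by a power penalty, in the spirit of Lewis's determinant maximization \cite{l78}.

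\section{Our Techniques}\label{sec:tech}

This section motivates the update rules. The proof does not depend on it.

\paragraph{Barycentric coordinates.}
Suppose that the affine functions $\ell_1,\dots,\ell_m$ are nonnegative on $K$ and sum to at most $n$ there. Then $T(y)=\sum_i\ell_i(y)z_i$ maps $K$ into $\conv(0,nz_1,\dots,nz_m)$, with the numbers $\ell_i(y)/n$ serving as barycentric coordinates. The linear part of $T$ is $J$. We want $|\det J|$ to grow while the points stay short, so we use the potential $\log|\det J|-\sum_i\|z_i\|^4$.

\paragraph{Making room for a cut.}
A cut through the point $T^{-1}(c)$ can be written as
\begin{align*}
\ell(y)=h^\top(T(y)-c)=\sum_i\delta_i\ell_i(y)-h^\top c,\qquad\text{where }\delta_i=h^\top z_i.
\end{align*}
If we insert $\ell$ and multiply each $\ell_i$ by $1-\delta_i$, the sum of the functions drops by the constant $h^\top c$. Restoring the bound $n$ by a common scaling then adds at least $h^\top c$ to $\log|\det J|$. Meanwhile, dividing each $z_i$ by $1-\delta_i$ raises the penalty by $4\sum_i\|z_i\|^4\delta_i$ to first order. The choice $c=4\sum_i\|z_i\|^4z_i$ makes these two terms cancel for every answer $h$ of the oracle.

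\paragraph{The gain.}
Normalize $\|h\|=\eta$. The second-order growth of the penalty is removed by contracting all points in direction $h$, which costs $O(\eta^2)$ in $\log|\det J|$. Pairing the new cut with the point $\lambda h$ gains about $\lambda\eta^2$ and incurs a penalty of $\lambda^4\eta^4$. For a large constant $\lambda$ and a small constant $\eta$, the net gain is a positive constant independent of $n$.

\bigskip
\noindent{\bf Organization.} Section~\ref{sec:preli} fixes the model and recalls the rank-one update formulas. Section~\ref{sec:method} contains the algorithm and the entire proof.

\section{Preliminaries}\label{sec:preli}

\subsection{Notations}

We write $[m]=\{1,\dots,m\}$, $e_i$ for the $i$-th standard basis vector, $\|\cdot\|$ for the Euclidean norm and $B(0,r)$ for the Euclidean ball of radius $r$. Logarithms are natural. In asymptotic bounds we assume $\kappa\ge2$.

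On a query $x\in\R^n$, the separation oracle either confirms that $x\in K$ or returns a vector $g\neq0$ such that $K$ lies in the half-space $\{y:g^\top(y-x)\ge0\}$. (A query outside $[-R,R]^n$ can be answered by a facet of the box.) As in \cite{jlsw20,og26}, time is measured in arithmetic operations on real numbers. We use comparisons and one square root per query.

\subsection{Basic results on matrices}

\begin{fact}[Matrix determinant lemma and Sherman-Morrison formula \cite{sm50}]\label{fac:rank_one}
Let $J\in\R^{n\times n}$ be invertible, let $u,v\in\R^n$, and put $\rho=1+v^\top J^{-1}u$. Then $\det(J+uv^\top)=\rho\det J$. If $\rho\ne0$, then
\begin{align*}
(J+uv^\top)^{-1}=J^{-1}-\rho^{-1}(J^{-1}u)(v^\top J^{-1}).
\end{align*}
\end{fact}

\section{Barycentric Cutting Plane Method}\label{sec:method}

\subsection{Main result}

Throughout, $\eta=1/100$ and $m=n/\eta^2=10^4n$. The constants are not optimized.

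\begin{definition}[Configuration, scores and potential]\label{def:config}
A \emph{configuration} is a list of pairs $(\ell_i,z_i)$, $i\in[m]$, where $\ell_i(y)=a_i^\top y+b_i$ is an affine function on $\R^n$ and $z_i\in\R^n$. It determines a region $P$, an affine map $T$ and its linear part $J$:
\begin{align*}
P=\Big\{y:\ \ell_i(y)\ge0\ \ \forall i\in[m],\ \ \sum_{i=1}^m\ell_i(y)\le n\Big\},\qquad
T(y)=\sum_{i=1}^m\ell_i(y)z_i,\qquad J=\sum_{i=1}^m z_ia_i^\top .
\end{align*}
The configuration is \emph{valid} if $J$ is invertible and $\|z_i\|\le2$ for all $i$. In that case its \emph{scores} and its \emph{potential} are
\begin{align*}
\sigma_i=a_i^\top J^{-1}z_i,\qquad \Phi=\log|\det J|-\sum_{i=1}^m\|z_i\|^4 .
\end{align*}
\end{definition}

Unlike leverage scores, the $\sigma_i$ need not lie in $[0,1]$. In Algorithm~\ref{alg:main}, the symbols $T$, $J$ and $\sigma_i$ always refer to the current configuration. In the lemmas, the superscript ``new'' marks values after the step under discussion.

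\begin{algorithm}[t]
\caption{Barycentric Cutting Plane Method}\label{alg:main}
\begin{algorithmic}[1]
\Procedure{Feasibility}{$n,R,\epsilon$} \Comment{Theorem~\ref{thm:main}}
\State $\ell_i(y)\gets(y_i+R)/(2R)$ and $z_i\gets e_i$ for $i\le n$;\quad $(\ell_i,z_i)\gets(0,0)$ for $n<i\le m$
\While{$|\det J|\le(2n/\epsilon)^n$}
  \If{$\|z_j\|>1$ for some $j$}
    \State $z_j\gets z_j/2$ if $\sigma_j\le1$, and $z_j\gets-z_j/2$ otherwise \label{line:halve} \Comment{Halve, Lemma~\ref{lem:halve}}
  \Else
    \State Pick $j$ minimizing $\sigma_j$ and set $(\ell_j,z_j)\gets(0,0)$ \label{line:drop} \Comment{Drop, Lemma~\ref{lem:drop}}
    \State $c\gets4\sum_i\|z_i\|^4z_i$ and $x\gets T^{-1}(c)$
    \State Query $x$. If $x\in K$, \Return $x$. Otherwise receive $g$
    \State Scale $g$ by a positive number so that $h:=J^{-\top}g$ has norm $\eta$
    \State If $h^\top c\ge n$, \Return ``no ball'' \label{line:flat}
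    \State $s\gets n/(n-h^\top c)$, and $\delta_i\gets h^\top z_i$ for all $i$ \label{line:cut_begin} \Comment{Cut, Lemma~\ref{lem:cut}}
    \State $\ell_i\gets s(1-\delta_i)\ell_i$ and $z_i\gets(z_i-5\delta_ih)/(1-\delta_i)$ for all $i\neq j$
    \State $\ell_j(y)\gets s\cdot g^\top(y-x)$ and $z_j\gets10h$ \label{line:cut_end}
  \EndIf
\EndWhile
\State \Return ``no ball''
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Formal version of Theorem~\ref{thm:intro}]\label{thm:main}
Let $K\subseteq[-R,R]^n$ be a convex set with a separation oracle, let $\epsilon>0$ and let $\kappa=nR/\epsilon$. Algorithm~\ref{alg:main} stops after $O(n\log\kappa)$ iterations, each of which takes at most one oracle call and $O(n^2)$ further operations. It returns either a point of $K$ or ``no ball''. In the second case, the intersection of $[-R,R]^n$ with the half-spaces returned by the oracle has volume less than $\vol(B(0,\epsilon))$, so $K$ contains no ball of radius $\epsilon$.
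\end{theorem}

The proof uses one lemma for each of the three steps and one for the running time. These are proved in the remaining subsections.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L\supseteq K$ be the intersection of $[-R,R]^n$ with the half-spaces returned so far. The initial configuration has $J=I/(2R)$, so it is valid and $\Phi=-n\log(2R)-n$. It satisfies $L\subseteq P$ because $0\le\ell_i\le1$ on the box for $i\le n$. By Lemmas~\ref{lem:halve}, \ref{lem:drop} and \ref{lem:cut}, every completed iteration preserves validity, preserves $L\subseteq P$, and raises $\Phi$ by at least $\eta^2$.

\emph{Running time.} If the loop condition holds after $k$ completed iterations, then
\begin{align*}
-n\log(2R)-n+k\eta^2\ \le\ \Phi\ \le\ \log|\det J|\ \le\ n\log(2n/\epsilon).
\end{align*}
Hence $k\le10^4n(1+\log(4\kappa))$. Lemma~\ref{lem:time} bounds the cost of each iteration.

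\emph{Correctness.} If the algorithm stops in Line~\ref{line:flat}, then $L$ lies in a hyperplane by Lemma~\ref{lem:cut}. Suppose instead that it stops because $|\det J|>(2n/\epsilon)^n$. Every $y\in P$ satisfies $\|T(y)\|\le\sum_i\ell_i(y)\|z_i\|\le2n$, and therefore
\[
\vol(L)\le\vol(P)\le\frac{\vol(B(0,2n))}{|\det J|}<\vol(B(0,\epsilon)).\qedhere
\]
\end{proof}

\subsection{Halving and dropping}

Replacing $z_j$ by $tz_j$ adds $(t-1)z_ja_j^\top$ to $J$. By Fact~\ref{fac:rank_one}, this gives
\begin{align}\label{eq:rescale}
\det J^{\new}=\big(1-(1-t)\sigma_j\big)\det J .
\end{align}

\begin{lemma}[Halving a long point]\label{lem:halve}
Applied to a valid configuration with $\|z_j\|>1$, Line~\ref{line:halve} yields a valid configuration with $P^{\new}=P$ and $\Phi^{\new}\ge\Phi+1/5$.
\end{lemma}

\begin{proof}
If $\sigma_j\le1$, then $t=1/2$ and the factor in \eqref{eq:rescale} is $1-\sigma_j/2\ge1/2$. If $\sigma_j>1$, then $t=-1/2$ and the factor is $1-3\sigma_j/2<-1/2$. In both cases $|\det J^{\new}|\ge|\det J|/2$, while $\|z_j\|^4$ decreases by more than $15/16$. Thus the configuration stays valid and $\Phi$ rises by at least $15/16-\log2>1/5$. The functions $\ell_i$ do not change, so neither does $P$.
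\end{proof}

\begin{lemma}[Dropping a pair]\label{lem:drop}
Applied to a valid configuration, Line~\ref{line:drop} yields a valid configuration with $P^{\new}\supseteq P$ and $\Phi^{\new}\ge\Phi-2\eta^2$.
\end{lemma}

\begin{proof}
Since $\sum_i\sigma_i=\tr[J^{-1}\sum_iz_ia_i^\top]=n$, the smallest score satisfies $\sigma_j\le n/m=\eta^2$. By \eqref{eq:rescale} with $t=0$, the determinant is multiplied by $1-\sigma_j\ge1-\eta^2\ge e^{-2\eta^2}$, and no norm $\|z_i\|$ increases. On $P$ we have $\ell_j\ge0$, so removing $\ell_j$ preserves the inequality $\sum_i\ell_i\le n$ there.
\end{proof}

\subsection{Adding a cut}

When the algorithm makes a query, all points have norm at most $1$ and the $j$-th pair is zero. These are the hypotheses of the next lemma.

\begin{lemma}[Progress of a cut]\label{lem:cut}
Consider a valid configuration with $\|z_i\|\le1$ for all $i$ and $(\ell_j,z_j)=(0,0)$. Let $c=4\sum_i\|z_i\|^4z_i$ and $x=T^{-1}(c)$. Let $g=J^\top h$ with $\|h\|=\eta$, and let $H=\{y:g^\top(y-x)\ge0\}$.
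\begin{enumerate}
\item If $h^\top c\ge n$, then $P\cap H$ lies in a hyperplane.
\item If $h^\top c<n$, then Lines~\ref{line:cut_begin}--\ref{line:cut_end} yield a valid configuration with $P^{\new}\supseteq P\cap H$ and $\Phi^{\new}\ge\Phi+3\eta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell(y)=g^\top(y-x)$ and $\delta_i=h^\top z_i$. Note that $|\delta_i|\le\eta$, and that the old $j$-th pair contributes zero to every sum below.

\emph{The region.} We have $\ell(y)=h^\top J(y-x)=h^\top(T(y)-c)=\sum_i\delta_i\ell_i(y)-h^\top c$. Hence for $y\in P\cap H$,
\begin{align}\label{eq:partition}
\ell(y)+\sum_i(1-\delta_i)\ell_i(y)=\sum_i\ell_i(y)-h^\top c\le n-h^\top c,
\end{align}
and every term on the left is nonnegative. If $h^\top c\ge n$, this forces $\ell(y)=0$, which proves part 1 because $g\ne0$. Otherwise $s=n/(n-h^\top c)>0$, and multiplying \eqref{eq:partition} by $s$ shows that $y\in P^{\new}$.

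\emph{The determinant.} The factors $1-\delta_i$ cancel in $z_i^{\new}(a_i^{\new})^\top$. Using $\sum_i\delta_ia_i^\top=h^\top J=g^\top$, we get
\begin{align}\label{eq:dilation}
J^{\new}=s\Big(\sum_i(z_i-5\delta_ih)a_i^\top+10hg^\top\Big)=s(J+5hg^\top).
\end{align}
As $g^\top J^{-1}h=\eta^2$, Fact~\ref{fac:rank_one} gives $\det J^{\new}=s^n(1+5\eta^2)\det J\neq0$. Moreover $n\log s=-n\log(1-h^\top c/n)\ge h^\top c$ and $\log(1+5\eta^2)\ge4\eta^2$. Therefore
\begin{align}\label{eq:det_gain}
\log|\det J^{\new}|\ge\log|\det J|+h^\top c+4\eta^2 .
\end{align}

\emph{The penalty.} Fix $i\ne j$. Since $25\eta^2\le1$ and $\|z_i\|\le1$,
\begin{align*}
\|z_i-5\delta_ih\|^2=\|z_i\|^2-(10-25\eta^2)\delta_i^2\le(1-9\delta_i^2)\|z_i\|^2 .
\end{align*}
By $81\delta_i^2\le2$ and Bernoulli's inequality,
\begin{align*}
(1-9\delta_i^2)^2\le1-16\delta_i^2=(1+4\delta_i)(1-4\delta_i)\le(1+4\delta_i)(1-\delta_i)^4 .
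\end{align*}
Together these give $\|z_i^{\new}\|^4\le(1+4\delta_i)\|z_i\|^4$. The new point has $\|z_j^{\new}\|^4=(10\eta)^4=\eta^2$. In particular, all points have norm at most $2$, so the new configuration is valid. Summing over $i$ and using $4\sum_i\delta_i\|z_i\|^4=h^\top c$, we obtain
\begin{align}\label{eq:penalty}
\sum_i\|z_i^{\new}\|^4\le\sum_i\|z_i\|^4+h^\top c+\eta^2 .
\end{align}
Subtracting \eqref{eq:penalty} from \eqref{eq:det_gain} gives $\Phi^{\new}\ge\Phi+3\eta^2$.
\end{proof}

\subsection{Running time analysis}

\begin{lemma}[Time per iteration]\label{lem:time}
Apart from oracle calls, the initialization and each iteration of Algorithm~\ref{alg:main} take $O(n^2)$ operations.
\end{lemma}

\begin{proof}
Let $A\in\R^{m\times n}$ have rows $a_i^\top$. Along with the configuration we store $\det J$, $J^{-1}$ and $G=AJ^{-1}$. Initially these are $(2R)^{-n}$, $2RI$ and $2RA$. The score $\sigma_i$ is the inner product of $z_i$ with the $i$-th row of $G$, and $x=J^{-1}(c-\sum_ib_iz_i)$. So all scores, the vectors $c,x,h$ and the new pairs can be computed in $O(mn)=O(n^2)$ operations.

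By \eqref{eq:dilation} and the observation preceding \eqref{eq:rescale}, an iteration changes $J$ and $A$ through $O(1)$ modifications of the following kinds, each of which leaves $J$ invertible.
\begin{itemize}
\item \emph{Adding a rank-one matrix to $J$.} Fact~\ref{fac:rank_one} gives the new determinant, and vectors $p,q$ such that $J^{-1}$ changes by $pq^\top$. Then $G$ changes by $(Ap)q^\top$.
\item \emph{Multiplying $J$ by $s$.} Multiply $\det J$ by $s^n$, and divide $J^{-1}$ and $G$ by $s$.
\item \emph{Scaling the rows of $A$.} Scale the rows of $G$ by the same factors.
\item \emph{Overwriting one row of $A$.} Recompute that row of $G$ from $J^{-1}$.
\end{itemize}
Each of these takes $O(mn)=O(n^2)$ operations.
\end{proof}

\begin{thebibliography}{JLSW20}

\bibitem[AV95]{av95}
David S. Atkinson and Pravin M. Vaidya.
A cutting plane algorithm for convex programming that uses analytic centers.
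\emph{Mathematical Programming}, 69:1--43, 1995.

\bibitem[JLSW20]{jlsw20}
Haotian Jiang, Yin Tat Lee, Zhao Song, and Sam Chiu-wai Wong.
An improved cutting plane method for convex optimization, convex-concave games and its applications.
In \emph{STOC}, pages 944--953, 2020. Full version: arXiv:2004.04250.

\bibitem[Kha80]{k80}
Leonid G. Khachiyan.
Polynomial algorithms in linear programming.
\emph{USSR Computational Mathematics and Mathematical Physics}, 20(1):53--72, 1980.

\bibitem[Lew78]{l78}
D. R. Lewis.
Finite dimensional subspaces of $L_p$.
\emph{Studia Mathematica}, 63:207--212, 1978.

\bibitem[LSW15]{lsw15}
Yin Tat Lee, Aaron Sidford, and Sam Chiu-wai Wong.
A faster cutting plane method and its implications for combinatorial and convex optimization.
In \emph{FOCS}, pages 1049--1065, 2015.

\bibitem[OG26]{og26}
Mark Obozov and Alexander Gasnikov.
Optimal oracle complexity across all dimensions with quadratic work per iteration.
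arXiv:2612.37288, 2026.

\bibitem[Sho77]{s77}
Naum Z. Shor.
Cut-off method with space extension in convex programming problems.
\emph{Cybernetics}, 13(1):94--96, 1977.

\bibitem[SM50]{sm50}
Jack Sherman and Winifred J. Morrison.
Adjustment of an inverse matrix corresponding to a change in one element of a given matrix.
\emph{Annals of Mathematical Statistics}, 21(1):124--127, 1950.

\bibitem[TKE88]{tke88}
S. P. Tarasov, L. G. Khachiyan, and I. I. Erlikh.
The method of inscribed ellipsoids.
\emph{Soviet Mathematics Doklady}, 37:226--230, 1988.

\bibitem[Vai89]{v89}
Pravin M. Vaidya.
A new algorithm for minimizing convex functions over convex sets.
In \emph{FOCS}, pages 338--343, 1989.

\bibitem[YL82]{yl82}
Boris Yamnitsky and Leonid A. Levin.
An old linear programming algorithm runs in polynomial time.
In \emph{FOCS}, pages 327--328, 1982.

\bibitem[YN76]{yn76}
David B. Yudin and Arkadi S. Nemirovski.
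Informational complexity and efficient methods for the solution of convex extremal problems (in Russian).
\emph{Ekonomika i Matematicheskie Metody}, 12:357--369, 1976.

\end{thebibliography}

\end{document}
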